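\documentclass{amsart}
\usepackage[a4paper,left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theoremint}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ch}{ch}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}

\begin{document}

\title[Chern classes of stable rank three bundles on $\PP^4$]{Chern classes of stable rank three bundles on the four-dimensional projective space}
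\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Vector bundles of small rank, stable bundles, Chern classes, Bogomolov inequality, reflexive sheaves}
\subjclass[2020]{Primary: 14J60; Secondary: 14F06, 14D20, 13C14}

\begin{abstract}
We determine, up to scaling, the Chern classes of $\mu$-stable rank three vector bundles on the complex projective space $\PP^4$. Given integers $c_1,c_2,c_3$, such a bundle with Chern classes $Nc_1,N^2c_2,N^3c_3$ exists for some $N>0$ if and only if $c_1^2<3c_2$. The bundles are given by an explicit transition matrix. They arise as locally free deformations of reflexive sheaves with finitely many singular points. The existence part extends to every smooth polarized fourfold.
\end{abstract}
\maketitle

\section*{Introduction}

One of the oldest questions on vector bundles over $\PP^n$ asks which Chern classes they can have, and which of these belong to stable bundles (see \cite{Sch}, \cite{Ha2} and \cite{OSS}). In low dimension there is a large supply of examples. Schwarzenberger \cite{Sw} showed that all pairs of integers are Chern classes of rank two bundles on $\PP^2$. Atiyah and Rees \cite{AR}, building on a construction of Horrocks, showed that every topological rank two bundle on $\PP^3$ is algebraic. The Chern classes of the stable ones are exactly the pairs with $c_1^2<4c_2$ and $c_1c_2$ even \cite{Ha1}.

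The situation changes on $\PP^4$. A general morphism of bundles with cokernel of rank three is expected to degenerate in codimension four, so the standard constructions give rank three sheaves with singular points. The indecomposable rank three bundles in the literature have special origins. There are the bundle of Tango and Vetter \cite{Ta,Ve} and its weighted versions \cite{Ca}, the restrictions of the Horrocks bundles on $\PP^5$ \cite{Ho,AO}, the symmetric square of the Horrocks--Mumford bundle \cite{HM}, the Sasakura bundle \cite{ADS}, and the bundles of Kumar, Peterson and Rao \cite{KPR}. To our knowledge these examples leave open whether the Chern classes of a stable rank three bundle on $\PP^4$ obey further restrictions, due to the rank being smaller than the dimension.

The pull-back by an endomorphism of $\PP^4$ given by forms of degree $N$ multiplies $c_i$ by $N^i$. It is therefore natural to study Chern classes up to this scaling. In this form we give a complete answer.

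\begin{theoremint}\label{main}
Let $c_1,c_2,c_3$ be integers. The following are equivalent:
\begin{itemize}
\item[(i)] $c_1^2<3c_2$;
\item[(ii)] for some $N>0$ there is a $\mu$-stable rank three vector bundle $\sE$ on $\PP^4$ with $c_i(\sE)=N^ic_i$ for $i=1,2,3$;
\item[(iii)] such a bundle exists for every sufficiently divisible $N>0$.
\end{itemize}
\end{theoremint}

Thus the strict Bogomolov inequality is the only restriction invariant under scaling. In particular there is no condition on the field generated by the Chern roots, beyond what this inequality implies. The factor $N$ cannot be omitted, because of Schwarzenberger's congruences. We do not determine its least value, so we do not obtain the exact list of Chern classes.

Theorem \ref{main} is a consequence of the following family of examples. The word \emph{admissible} refers to a few numerical conditions, listed in Definition \ref{adm}.

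\begin{theoremint}\label{family}
For every admissible sextuple $(m,n,d,\alpha,\beta,w)$ there is a rank three vector bundle $\sE$ on $\PP^4$ with
\[
c_1(\sE)=0,\qquad c_2(\sE)=2\alpha\beta-3w^2,\qquad c_3(\sE)=2\alpha\beta(w-mnd)-2w^3 .
\]
\end{theoremint}

The proof has two steps. First we construct a reflexive sheaf with the required Chern classes, by Serre's method applied to a double structure on a non-reduced complete intersection surface. The double structure is of the kind introduced by Ferrand \cite{Fe}. It is combined with a $2\times2$ matrix whose determinant is a product of two powers. Identities of this type go back to Kumar \cite{Ku} and to \cite{KPR}. The resulting sheaf has finitely many singular points. At each of them it is the sum of a line bundle and the pull-back of the null correlation module by functions of the form $(u^2,f^3,p,q)$.

In the second step we deform this sheaf to a vector bundle. The main point is that the singularity just described can be smoothed by a unipotent transition matrix, so that the smoothing can be written down globally. Its multiplicity $6=3!$ is reminiscent of Suslin's theorem on unimodular rows \cite{Su}, although we do not use that result.

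In Section \ref{s1} we prove three criteria for local freeness. Section \ref{s2} contains the local smoothing. In Section \ref{s3} we carry out the global construction and prove Theorem \ref{family}. In Section \ref{s4} we deal with stability, prove Theorem \ref{main} and extend its existence part to arbitrary polarized fourfolds.

\section{Reflexive sheaves defined by a transition matrix}\label{s1}

We work over $\CC$. In this section $A$ is the coordinate ring of a smooth affine variety, and $u,f\in A$ are such that $V(u,f)$ has codimension two.

\begin{definition}
For $g\in\GL_r(A_{uf})$ we set
\[
M(g)=\{\xi\in A_f^{\,r}\mid g\xi\in A_u^{\,r}\}.
\]
\end{definition}

This is the module of sections of the vector bundle on $\Spec A\setminus V(u,f)$ with transition matrix $g$. Hence it is finitely generated and reflexive, and it is locally free outside $V(u,f)$. We will use the following facts without further mention.
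\begin{itemize}
\item If $h\in\GL_r(A_u)$ and $h'\in\GL_r(A_f)$, then $M(hgh')\cong M(g)$.
\item The dual of $M(g)$ is $M({}^tg^{-1})$.
\item Let $\varphi\colon\Spec A'\to\Spec A$ be a morphism of smooth varieties such that $\varphi^{-1}V(u,f)$ has codimension two. If $M(g)$ is free at $\varphi(P)$, then $M(\varphi^*g)$ coincides with $\varphi^*M(g)$ near $P$, so it is free at $P$. Indeed, near $P$ both modules are reflexive and they agree outside codimension two.
\end{itemize}

Let $H=A_{uf}/(A_u+A_f)$. For a row $\sigma=(\sigma_1,\sigma_2)$ with entries in $A_{uf}$ we write
\[
g_\sigma=\begin{pmatrix}1&\sigma\\0&I_2\end{pmatrix}\in\GL_3(A_{uf}).
\]
The definition gives the two exact sequences
\begin{gather}
0\to A\to M(g_\sigma)\to A^2\xrightarrow{\ \sigma\ }H,\label{serre}\\
0\to A^2\to M(g_\sigma)^\vee\to A\xrightarrow{\ {}^t\sigma\ }H^{\oplus2}.\label{serredual}
\end{gather}

\begin{lemma}\label{length}
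Let $A=A_0[u,f]$ be a polynomial ring over $A_0$. Suppose that the $\CC[u,f]$-submodule of $H\otimes_{A_0}\CC(P)$ generated by $\sigma_1(P)$ and $\sigma_2(P)$ has the same length for all closed points $P\in\Spec A_0$. Then $M(g_\sigma)$ is locally free.
\end{lemma}

\begin{proof}
The $A_0$-module $H$ is free on the classes $u^{-i}f^{-j}$ with $i,j\geq1$. The image $T$ of $\sigma$ is killed by a power of $(u,f)$. So it is the image of a map between free $A_0$-modules of finite rank, and by hypothesis this map has constant rank. Hence $T$ and $H/T$ are flat over $A_0$, and \eqref{serre} stays exact after tensoring with $\CC(P)$. Comparing with \eqref{serre} for $\sigma(P)$ we obtain $M(g_\sigma)\otimes\CC(P)\cong M(g_{\sigma(P)})$. The latter is reflexive over $\CC[u,f]$, thus locally free of rank three. So all the fibres of $M(g_\sigma)$ have dimension three.
\end{proof}

The second criterion concerns double structures on $V(u,f)$.

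\begin{lemma}\label{double}
Let $U$ and $F$ be positive powers of $u$ and $f$. Let $\pi$ and $\tau$ be rows in $A^2$ with $\pi_1\tau_2-\pi_2\tau_1=hF$ for some $h\in A$, and let
\[
\sigma=\frac{\pi}{U^2F}+\frac{\tau}{UF^2}.
\]
Then $M(g_\sigma)$ is locally free outside $V(u,f,\pi_1,\pi_2,\tau_1,\tau_2,h)$.
\end{lemma}

\begin{proof}
Put $G_i=F\pi_i+U\tau_i$. Clearing denominators identifies $M(g_\sigma)$ with the module of syzygies of $U^2,F^2,G_1,G_2$. Let $I$ be the ideal generated by these four elements. It is enough to show that $I$ is perfect of codimension two at the points of $V(u,f)$ under consideration, so we localize at one of them.

If an entry of $\pi$ is a unit, after a change of basis of $A^2$ we have $\pi=(1,0)$ and $\tau_2\in(F)$. Then $G_2\in(UF)$ and $I=(U^2,F+U\tau_1)$ is a complete intersection. The case in which an entry of $\tau$ is a unit is symmetric.

Suppose that $h$ is a unit. Since $\tau_2G_1-\tau_1G_2=hF^2$, we have $I=(U^2,G_1,G_2)$. The maximal minors of
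\[
\begin{pmatrix}
hU+\pi_1\pi_2&-\pi_1^2&-h\tau_1\\
\pi_2^2&hU-\pi_1\pi_2&-h\tau_2
\end{pmatrix}
\]
are $h^2U^2$, $-h^2G_2$ and $h^2G_1$. We conclude by the Hilbert--Burch theorem.
\end{proof}

The last criterion says that freeness is preserved in families. The argument is a standard one of Lefschetz type (cf.\ \cite{SGA2}).

\begin{lemma}\label{open}
Let $g\in\GL_r(A[\varepsilon]_{uf})$ and $g_0=g|_{\varepsilon=0}$. Suppose that $M(g)$ is free at the generic points of $V(u,f,\varepsilon)$. If $M(g_0)$ is free at $P$, then $M(g)$ is free at $(P,0)$.
\end{lemma}

\begin{proof}
Let $B$ be the local ring at $(P,0)$ and let $M=M(g)\otimes B$. Let $\Omega\subset\Spec B$ be the locus where $M$ is free, and $\Omega_0=\Omega\cap V(\varepsilon)$. By hypothesis the complement of $\Omega_0$ has codimension at least three in $V(\varepsilon)$. Hence $H^0(\Omega_0,\sO)=B/\varepsilon B$ and $H^1(\Omega_0,\sO)=0$. The vector bundle $M|_{\Omega_0}$ agrees with $M(g_0)$ outside codimension two, so it is trivial. We obtain an exact sequence
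\[
0\to M\xrightarrow{\varepsilon}M\to(B/\varepsilon B)^r\to H^1(\Omega,M)\xrightarrow{\varepsilon}H^1(\Omega,M)\to0 .
\]
Being reflexive, $M$ is the kernel of a map $B^i\to B^j$. Let $C$ be its image. The complement of $\Omega$ also has codimension at least three, so $H^1(\Omega,M)$ is a quotient of $H^0(\Omega,C)\subset B^j$. Thus it is finitely generated, and it vanishes by Nakayama's lemma. Therefore $M/\varepsilon M\cong(B/\varepsilon B)^r$ and $M$ is free.
\end{proof}

\section{Smoothing of a null correlation singularity}\label{s2}

In this section $A=\CC[u,f,p,q,a,b]$. Let
\begin{equation}\label{gamma}
\Lambda=\frac{p}{u^4f^3}+\frac{q}{u^2f^6},\qquad
\gamma(p,q,a,b)=\begin{pmatrix}
1&\dfrac{a}{uf^3}&\Lambda+\dfrac{ab}{u^3f^4}\\[9pt]
0&1&\dfrac{2b}{u^2f}\\[9pt]
0&0&1
\end{pmatrix}.
\end{equation}
For $a=b=0$ the module $M(\gamma)$ has a free summand of rank one. The other summand is the pull-back by $(u^2,f^3,p,q)$ of the module of a null correlation bundle on $\PP^3$, and it is singular at the origin. We show that the singularity disappears as soon as $ab\neq0$.

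\begin{proposition}\label{smoothing}
The module $M(\gamma)$ is locally free outside $V(u,f,p,q,ab)$.
\end{proposition}

We start with a computation. Denote by $[i,j]$ the class of $u^{-i}f^{-j}$, which is zero unless $i,j\geq1$.

\begin{lemma}\label{tennine}
Let $(p,q,s)\in\CC^3$ be non-zero.
\begin{itemize}
\item[(i)] The $\CC[u,f]$-module generated by
\[
\xi_1=p[2,3]-s[1,4],\qquad \xi_2=p[4,2]+q[2,5]+s[3,3]
\]
has length $10$.
\item[(ii)] The $\CC[u,f]$-module generated by
\[
\eta_1=p[3,3]+q[1,6]+s[2,4],\qquad \eta_2=q[2,3]-s[3,1]
\]
has length $9$.
\end{itemize}
\end{lemma}

\begin{proof}
The span $L$ of $[1,1],[1,2],[1,3],[2,1],[2,2]$ is a submodule of length $5$. We compute modulo $L$.

In case (i) the elements $u\xi_1$, $f\xi_1$, $u^2\xi_2$, $uf^2\xi_2$ and $f^3\xi_2$ belong to $L$. So modulo $L$ the module is spanned by $\xi_2$, $u\xi_2$, $f\xi_2$ and
\[
\xi_1=p[2,3]-s[1,4],\qquad uf\xi_2\equiv p[3,1]+q[1,4],\qquad f^2\xi_2=q[2,3]+s[3,1].
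\]
These satisfy $q\xi_1+s\,uf\xi_2\equiv p\,f^2\xi_2$, hence the length is at most $5+5=10$.

In case (ii) the elements $u^2\eta_1$, $uf\eta_1$, $f^3\eta_1$, $u\eta_2$ and $f\eta_2$ belong to $L$. So modulo $L$ the module is spanned by $\eta_1$, $f\eta_1$ and
\[
u\eta_1=p[2,3]+s[1,4],\qquad f^2\eta_1\equiv p[3,1]+q[1,4],\qquad \eta_2=q[2,3]-s[3,1].
\]
These satisfy $q\,u\eta_1-s\,f^2\eta_1\equiv p\eta_2$, hence the length is at most $5+4=9$.

In both cases the set of triples $(p,q,s)$ for which the length is smaller is closed. It is invariant under the diagonal torus $(\CC^*)^3$, as one sees by rescaling $u$, $f$ and the two generators. If it contained a non-zero point, it would then contain a coordinate vector. At the three coordinate vectors the module in (i) is generated by $\{[2,3],[4,2]\}$, $\{[2,5]\}$ and $\{[1,4],[3,3]\}$, and it has length $10$. The module in (ii) is generated by $\{[3,3]\}$, $\{[1,6],[2,3]\}$ and $\{[2,4],[3,1]\}$, and it has length $9$.
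\end{proof}

\begin{proof}[Proof of Proposition \ref{smoothing}]
Let $X$ and $Y$ be positive powers of $u$ and $f$. For $\lambda,\mu\in A_{uf}$ we have
\begin{equation}\label{reduce}
\begin{pmatrix}1&\lambda&\mu\\0&1&(XY)^{-1}\\0&0&1\end{pmatrix}
\begin{pmatrix}1&0&0\\0&-Y^{-1}&0\\0&X&Y\end{pmatrix}
=\begin{pmatrix}1&0&0\\0&0&X^{-1}\\0&X&Y\end{pmatrix}g_\sigma,
\end{equation}
where $\sigma=(X\mu-\lambda/Y,\,Y\mu)$. Hence the first matrix in \eqref{reduce} defines the same module as $g_\sigma$. Put $s=ab$.

\smallskip
\textbf{Step 1:} the points with $b\neq0$.

Conjugating $\gamma$ by $\diag(1,2b,1)$ we obtain the first matrix in \eqref{reduce}, with
\[
(X,Y)=(u^2,f),\qquad \lambda=\frac{2s}{uf^3},\qquad \mu=\Lambda+\frac{s}{u^3f^4}.
\]
The class of $\sigma$ is $(\xi_1,\xi_2)$. By Lemmas \ref{length} and \ref{tennine}, $M(\gamma)$ is free at all the points with $b\neq0$ and $(p,q,s)\neq0$.

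\smallskip
\textbf{Step 2:} the points with $a\neq0$.

We consider the dual module. Take ${}^t\gamma^{-1}$, reverse the order of the basis and conjugate by $\diag(1,a,-1)$. We obtain the first matrix in \eqref{reduce}, with
\[
(X,Y)=(u,f^3),\qquad \lambda=-\frac{2s}{u^2f},\qquad \mu=\Lambda-\frac{s}{u^3f^4}.
\]
Now the class of $\sigma$ is $(\eta_1,\eta_2)$. So $M(\gamma)$ is free at all the points with $a\neq0$ and $(p,q,s)\neq0$.

\smallskip
\textbf{Step 3:} the points with $b=0$ and $(p,q)\neq0$.

We have $\gamma|_{b=0}=g_\sigma$, where $\sigma$ has class $(a[1,3],\Lambda)$. In $H$ we have $u^2\Lambda=p[2,3]$ and $f^3\Lambda=q[2,3]$. So for $(p,q)\neq0$ the module generated by $\Lambda$ contains the one generated by $[2,3]$, with quotient $\CC[u,f]/(u^2,f^3)$. It has length $12$ and contains $[1,3]$. By Lemma \ref{length}, $M(\gamma|_{b=0})$ is locally free where $(p,q)\neq0$. By Step 2, $M(\gamma)$ is free at the generic point of $V(u,f,b)$. We conclude by Lemma \ref{open} with $\varepsilon=b$.
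\end{proof}

\section{Construction of rank three bundles on $\PP^4$}\label{s3}

We first write down a transition matrix over a polynomial ring. Then we replace the variables with forms on $\PP^4$.

\begin{construction}\label{universal}
Let $m,n$ be positive integers and $k=m+n$. In the ring $A=\CC[x,y,z,v_1,v_2,t,a,b]$ we set
\[
u=x,\qquad f=y^k,\qquad U=u^2,\qquad F=f^3 .
\]
Choose a factorization
\[
(v_1v_2)^k-(zy^3)^k=Q_1Q_2,
\]
where $Q_1$ is the product of $n$ of the factors $v_1v_2-\zeta zy^3$ with $\zeta^k=1$, and $Q_2$ is the product of the other $m$. Consider the two rows and the column
\[
\pi=(v_1^k,\ Q_1),\qquad \tau=(Q_2,\ v_2^k),\qquad \nu={}^t(v_2^k,\ -Q_2).
\]
They satisfy $\tau\nu=0$ and $\pi\nu=\pi_1\tau_2-\pi_2\tau_1=z^kF$. Moreover
\begin{equation}\label{mody}
\pi\equiv v_1^n\,(v_1^m,v_2^n),\qquad \tau\equiv v_2^m\,(v_1^m,v_2^n)\pmod y .
\end{equation}
We define
\[
\sigma_0=\frac{\pi}{U^2F}+\frac{t\,\tau}{UF^2},\qquad
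\sigma=\sigma_0+\frac{(a,\,0)}{uf^3}-\frac{ab\,v_2^k\,\tau}{u^3f^4},
\]
and
\begin{equation}\label{g}
g=\begin{pmatrix}1&\sigma\\0&I_2\end{pmatrix}
\begin{pmatrix}1&0\\0&I_2+\dfrac{2b}{u^2f}\,\nu\tau\end{pmatrix}\in\GL_3(A_{uf}).
\end{equation}
\end{construction}

\begin{proposition}\label{free}
The module $M(g)$ is free at every point which satisfies either $v_2\neq0$ or $a=b=0$, and which does not belong to
\[
Z=V(x,y,v_1,t,ab)\cup V(x,y,v_1,v_2,z).
\]
\end{proposition}

\begin{proof}
On the open set $v_2\neq0$ the columns $\nu$ and $e={}^t(0,v_2^{-k})$ form a basis of $A^2$. The endomorphism $\nu\tau$ kills $\nu$ and sends $e$ to $\nu$. Moreover
\[
\sigma\nu=\frac{z^k}{U^2}+\frac{av_2^k}{uf^3},\qquad
\sigma e=\frac{Q_1v_2^{-k}}{u^4f^3}+\frac{t}{u^2f^6}-\frac{ab\,v_2^k}{u^3f^4}.
\]
Write \eqref{g} in this basis. Multiplying on the left by an elementary matrix with entries in $A_u$, we remove the term $z^k/U^2$ from the first factor. The product of the two factors is then the matrix
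\[
\gamma\bigl(Q_1v_2^{-k},\ t,\ av_2^k,\ b\bigr)
\]
of \eqref{gamma}. Since $Q_1\equiv(v_1v_2)^n$ modulo $y$, Proposition \ref{smoothing} gives the statement for $v_2\neq0$.

For $a=b=0$ the matrix $g$ becomes $g_{\sigma_0}$. We apply Lemma \ref{double} to the rows $\pi$ and $t\tau$, with $h=tz^k$. By \eqref{mody}, $M(g_{\sigma_0})$ is locally free outside
\[
V(x,y,v_1,t)\cup V(x,y,v_1,v_2,z).
\]
Now we use Lemma \ref{open} twice, first for $g|_{b=0}$ with $\varepsilon=a$ and then for $g$ with $\varepsilon=b$. Its hypothesis holds both times by the first part of the proof, because $v_1v_2\neq0$ at the generic points concerned.
\end{proof}

The next definition collects the conditions under which $g$ can be made homogeneous.

\begin{definition}\label{adm}
Let $m,n,d,\alpha,\beta$ be positive integers, let $w$ be an integer and $k=m+n$. The sextuple $(m,n,d,\alpha,\beta,w)$ is \emph{admissible} if
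\begin{equation}\label{relation}
knd=2\alpha+\beta-3w
\end{equation}
and the following eight numbers are positive integers:
\begin{align*}
\deg x&=\alpha/2, & \deg z&=kd-\beta/k,\\
\deg y&=\beta/(3k), & \deg t&=(n^2-m^2)d+\beta-\alpha,\\
\deg v_1&=nd, & \deg a'&=knd-3\alpha/2-md,\\
\deg v_2&=md, & \deg b'&=\alpha+\beta/3-2kmd-md .
\end{align*}
\end{definition}

\begin{construction}\label{bundles}
Fix an admissible sextuple and let $R$ be the homogeneous coordinate ring of $\PP^4$. Choose general forms $x,y,z,v_1,v_2,t,a',b'\in R$ of the degrees above. In particular no five of them have a common zero in $\PP^4$. For $\varepsilon\in\CC$, let $g_\varepsilon$ be the matrix obtained from \eqref{g} by substituting these forms and
\[
a=\varepsilon v_2a',\qquad b=\varepsilon v_2b' .
\]
The forms $U$ and $F$ have degrees $\alpha$ and $\beta$. The entries of $\pi$ have degree $knd$, and those of $\tau$ and $\nu$ have degree $kmd$. Using \eqref{relation} one checks that all four terms of $\sigma$ have degree $-3w$, and that $b\,\nu\tau/(u^2f)$ has degree $0$. Hence $M(g_\varepsilon)$ is a graded submodule of $R_y(-2w)\oplus R_y(w)^{\oplus2}$. We denote by $\sE_\varepsilon$ the corresponding reflexive sheaf of rank three on $\PP^4$.
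\end{construction}

Theorem \ref{family} is contained in the following statement.

\begin{proposition}\label{chern}
For $\varepsilon\neq0$ the sheaf $\sE_\varepsilon$ is locally free, and
\[
c_1(\sE_\varepsilon)=0,\qquad c_2(\sE_\varepsilon)=2\alpha\beta-3w^2,\qquad c_3(\sE_\varepsilon)=2\alpha\beta(w-mnd)-2w^3 .
\]
\end{proposition}

\begin{proof}
The chosen forms define a morphism $\varphi\colon(\mathbb A^5\setminus0)\times\mathbb A^1\to\Spec A$, where $\varepsilon$ is the coordinate on $\mathbb A^1$. At every point of its image either $v_2\neq0$ or $a=b=0$. Since no five of the forms have a common zero, $\varphi^{-1}(Z)$ is the set $x=y=v_1=t=\varepsilon=0$. By Proposition \ref{free}, $\sE_\varepsilon$ is locally free for $\varepsilon\neq0$.

Let $\Pi\cong\PP^3$ be a general hyperplane. It avoids the finite set $V(x,y,v_1,tv_2)$. By the same argument the sheaves $\sE_\varepsilon|_\Pi$, for all $\varepsilon\in\CC$, form a vector bundle on $\Pi\times\mathbb A^1$. So it is enough to compute the Chern classes of $\sE_0|_\Pi$. Restricting \eqref{serre} to $\Pi$ we have an exact sequence
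\[
0\to\sO_\Pi(-2w)\to\sE_0|_\Pi\to\sO_\Pi(w)^{\oplus2}\xrightarrow{\ \sigma_0\ }\sT\to0 .
\]
Let $D\subset\Pi$ be the curve $U=F=0$. The classes of $1/(U^2F)$ and $1/(UF^2)$ generate a module which is locally an extension of $\sO_D^{\oplus2}$ by the copy of $\sO_D$ generated by $1/(UF)$. The matrix with rows $\pi$ and $t\tau$ vanishes nowhere on $D$ by \eqref{mody}, and its determinant is zero on $D$. Hence its image is a line bundle $\sL$ on $D$. Since $U\sigma_0$ and $F\sigma_0$ have the classes of $\pi/(UF)$ and $t\tau/(UF)$, we get
\[
0\to\sO_D(\alpha+\beta-2w)\to\sT\to\sL\to0 .
\]
By \eqref{mody}, on the reduced curve $x=y=0$ the quotient $\sO(w)^{\oplus2}\to\sL$ is given by $(v_1^m,v_2^n)$. So $\sL$ restricts there to $\sO(w+mnd)$, and it has the same Hilbert polynomial as $\sO_D(w+mnd)$.

Let $h$ be the hyperplane class of $\Pi$. Then $\ch\sO_D(j)=\alpha\beta h^2\bigl(1+(j-\frac{\alpha+\beta}2)h\bigr)$, and therefore
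\[
\ch(\sE_0|_\Pi)=\bigl(3+3w^2h^2-w^3h^3\bigr)-\bigl(2\alpha\beta h^2+\alpha\beta(mnd-w)h^3\bigr).
\]
Thus $c_1=0$, and the statement follows from $\ch_2=-c_2$ and $\ch_3=c_3/2$.
\end{proof}

\section{Stable bundles with prescribed Chern classes}\label{s4}

Recall that a rank three bundle $\sE$ on $\PP^n$ with $c_1(\sE)=0$ is $\mu$-stable if and only if $H^0(\sE)=H^0(\sE^\vee)=0$ (see \cite[Chapter II, \S1.2]{OSS}).

\begin{proposition}\label{stable}
Let $(m,n,d,\alpha,\beta,w)$ be admissible, with
\[
0<2w<\min(\alpha,\beta)\qquad\text{and}\qquad w+kmd<\alpha .
\]
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $w<mnd$;
\item[(b)] $w<kmd<\beta-w$.
\end{itemize}
Then $\sE_\varepsilon$ is $\mu$-stable for general $\varepsilon$.
\end{proposition}

\begin{proof}
A section of $\sE_\varepsilon$ is a homogeneous vector $\xi\in R_y^{\,3}$ of fixed degree such that $g_\varepsilon\xi$ has no pole along $y=0$. The order of the pole of $\xi$ is bounded by that of $g_\varepsilon^{-1}$, hence independently of $\varepsilon$. So $H^0(\sE_\varepsilon)$ is cut out in a fixed finite-dimensional space by linear equations which are polynomial in $\varepsilon$. The same holds for $H^0(\sE_\varepsilon^\vee)$. It is therefore enough to prove that both groups vanish for $\varepsilon=0$.

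By \eqref{serredual} and $w>0$, a section of $\sE_0^\vee$ is determined by a form $G$ of degree $2w$ such that $G\sigma_0$ has class zero. Multiplying by $U$ we get $Gv_1^k\in(U,F)$, thus $G\in(U,F)$. Since $2w<\min(\alpha,\beta)$, we have $G=0$.

By \eqref{serre}, a section of $\sE_0$ is determined by a column $r$ of two forms of degree $w$ such that $\sigma_0r$ has class zero. Multiplying by $F$ we get $t\,\tau r\in(U,F)$, thus $\tau r\in(U,F)$. As $\deg(\tau r)=w+kmd<\alpha$, the form $\tau r$ is divisible by $F=y^{3k}$. Suppose that $r\neq0$.

In case (a) write $r=y^jr'$, with $r'$ not divisible by $y$. Since $w<\beta$ we have $j<3k$, so $y$ divides $\tau r'$. By \eqref{mody}, $r'$ is a non-zero syzygy of the regular sequence $v_1^m,v_2^n$ over $R/(y)$. Its degree is then at least $mnd>w$, which is impossible.

In case (b) we have $\deg(\tau r)<\beta$, so $\tau r=0$. The entries of $\tau$ are coprime, hence $r$ is a multiple of $\nu$. This is impossible because $kmd>w$.
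\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (iii) implies (ii). If (ii) holds, then $c_1^2\leq3c_2$ by the Bogomolov inequality. In case of equality $\sE$ would be projectively flat \cite{UY}. As $\PP^4$ is simply connected, it would be a direct sum of line bundles, against stability. So (ii) implies (i).

Assume (i). When $3$ divides $N$ we can twist by $\sO(Nc_1/3)$, and we can also dualize. So it is enough to treat rational triples with $c_1=0$, $c_2>0$ and $c_3\leq0$.

For fixed $m$ and $n$, all the equalities and inequalities in Definition \ref{adm} and Proposition \ref{stable} are linear and homogeneous in $(d,\alpha,\beta,w)$. Hence it suffices to find positive integers $m,n$ and positive \emph{rational} numbers $d,\alpha,\beta,w$ satisfying them, together with
\begin{equation}\label{target}
2\alpha\beta-3w^2=c_2,\qquad 2\alpha\beta(w-mnd)-2w^3=c_3 .
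\end{equation}
Indeed, $(m,n,Nd,N\alpha,N\beta,Nw)$ is then admissible for all sufficiently divisible $N$, and Propositions \ref{chern} and \ref{stable} give the required bundle.

Let $0<w\leq1$ and $\alpha\gg0$ be rational, and put
\begin{equation}\label{choice}
\beta=\frac{c_2+3w^2}{2\alpha},\qquad e=\frac{w^3+c_2w-c_3}{c_2+3w^2},\qquad l=2\alpha+\beta-3w-e .
\end{equation}
The number $e$ is positive and bounded above independently of $w$ and $\alpha$, so $l=2\alpha+O(1)$ is positive too. Choose positive integers $m,n$ with $n/m=l/e$, and set $d=e/(mn)$. Then
\[
mnd=e,\qquad n^2d=l,\qquad m^2d=e^2/l,\qquad md\leq e .
\]
Thus $knd=l+e$, which is \eqref{relation}, and \eqref{target} holds by the choice of $\beta$ and $e$. As $\alpha\to\infty$ we have, uniformly in $w$,
\begin{gather*}
kmd=O(1),\qquad k\deg z=2\alpha+O(1),\qquad \deg t=\alpha+O(1),\\
\deg a'=\alpha/2+O(1),\qquad \deg b'=\alpha+O(1).
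\end{gather*}
We fix $\alpha$ so large that, for all $0<w\leq1$, the eight degrees are positive and $w+kmd<\alpha$.

Now let $w$ tend to $0$. Since $\beta>c_2/(2\alpha)$, we have $2w<\min(\alpha,\beta)$ for small $w$. If $c_3<0$, then $mnd=e$ tends to $-c_3/c_2>0$, and condition (a) holds for small $w$. If $c_3=0$, then $e=w+O(w^3)$ while $l$ has a positive limit. So
\[
kmd=e+\frac{e^2}{l}=w+\frac{w^2}{l}+O(w^3),
\]
and condition (b) holds for small $w$.
\end{proof}

\begin{remark}
The sextuple $(m,n,d,\alpha,\beta,w)=(1,5,2,24,18,2)$ is admissible and satisfies the hypotheses of Proposition \ref{stable}, case (a). The forms $x,y,z,v_1,v_2,t,a',b'$ have degrees $12,1,9,10,2,42,22,4$. We obtain a $\mu$-stable bundle with Chern classes $(0,852,-6928)$, whose Chern polynomial is irreducible over $\mathbb Q$.
\end{remark}

\begin{remark}
Topological rank three bundles on $\PP^4$ are determined by their Chern classes (see \cite{Ya} and \cite{Op}). So Theorem \ref{main} can be restated as follows. A topological rank three bundle on $\PP^4$ acquires a $\mu$-stable algebraic structure after pull-back by some finite endomorphism if and only if $c_1^2<3c_2$.
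\end{remark}

We conclude with the extension to other fourfolds.

\begin{corollary}
Let $X$ be a smooth projective fourfold with an ample divisor $H_X$, and let $c_1,c_2,c_3$ be integers with $c_1^2<3c_2$. For every sufficiently divisible $N>0$ there is a rank three bundle on $X$, $\mu$-stable with respect to $H_X$, with Chern classes $N^ic_iH_X^i$.
\end{corollary}

\begin{proof}
Take a finite morphism $\varphi\colon X\to\PP^4$ with $\varphi^*\sO(1)\cong\sO_X(jH_X)$ for some $j>0$. It is enough to show that $\varphi^*\sE$ is $\mu$-stable for each bundle $\sE$ of Theorem \ref{main}. It is polystable by \cite[\S3.2]{HL}, so we need only check that it is simple.

Write $\varphi_*\sO_X=\sO\oplus\sK$. The preimage of a general line is a smooth connected curve, so $\sK$ restricts to that line as a sum of negative line bundles. Hence every non-zero subsheaf of $\sK$ has negative slope. Since $\sE\otimes\sE^\vee$ is $\mu$-semistable of slope zero, we get $H^0(\sE\otimes\sE^\vee\otimes\sK)=0$. By the projection formula $\varphi^*\sE$ is simple.
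\end{proof}

\end{document}
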